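\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\newtheorem{thmI}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\su}{\widehat{u}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\car}{\mathsf{char}}
\newcommand{\ord}{\mathsf{ord}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Function fields over dyadic henselian fields]{The $u$-invariant of function fields over dyadic henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

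\begin{abstract}
Let $K$ be a henselian valued field of residue characteristic $2$, with no condition on value group, residue field or defect. We prove that $u(F)\leq 4u(K)$ for every function field in one variable $F/K$, and that the factor $4$ is optimal. For defectless $K$, the transfer principle of Becher, Daans and Mehmeti extends to residue characteristic $2$ up to a factor of at most $2$. The discrete case gives a bound conjectured by Parimala and Suresh. We also show that the underlying local-global principle fails in two variables, even for forms of arbitrarily large dimension.

\medskip\noindent
{\sc Classification (MSC 2020):} 11E04, 11E81, 12J10, 14H05, 14P05
\end{abstract}

\maketitle

\section{Introduction}

For a nonreal field $K$, the \emph{$u$-invariant} $u(K)$ is the supremum of the dimensions of the anisotropic quadratic forms over $K$. A basic problem, recalled in the introduction of \cite{BDM}, is whether $u(F)$ is bounded in terms of $u(K)$ and the transcendence degree of an extension $F/K$. In characteristic $2$ the answer is positive, because there
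\begin{equation}\label{eq:char2}
[K:K^{(2)}]\leq u(K)\leq 2[K:K^{(2)}],
\end{equation}
where $K^{(2)}$ is the subfield of squares; see \cite[Cor.~1]{MMW91}. In any other characteristic the problem is open already for $F=K(X)$. Following \cite{BDM}, we write
$$\su(K)=\tfrac12\sup\{u(F)\mid F/K\text{ function field in one variable}\}.$$

Let $v$ be a henselian valuation on $K$, with value group $vK$ and residue field $Kv$. If $\car(Kv)\neq 2$, then Becher, Daans and Mehmeti \cite[Theorem~6.2]{BDM} proved that
\begin{equation}\label{eq:BDM}
\su(K)=[vK:2vK]\cdot\su(Kv),
\end{equation}
extending work of Harbater, Hartmann and Krashen \cite{HHK09}. They single out the \emph{dyadic} case, where $\car(Kv)=2$, as the remaining challenge.

In characteristic $0$, earlier work on that case concerns discrete valuations. Parimala and Suresh obtained $u(F)\leq 8$ when $Kv$ is perfect \cite{PS14}, and the finiteness of $u(F)$ when $[Kv:Kv^{(2)}]$ is finite \cite{PS15}. In \cite{PS14} they conjectured that $u(F)\leq 8[Kv:Kv^{(2)}]$. For non-discrete valuations, the defect is a further obstacle: even $u(K)$ need not be determined by $vK$ and $Kv$, as \cite[Example~4.8]{BDM} shows.

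We attach to a dyadic valued field of characteristic $0$ a number $e(K,v)$ which plays the role of $[K:K^{(2)}]$ in \eqref{eq:char2} and takes the defect into account. With it, the problem above can be settled in one variable for all dyadic henselian fields.

\begin{thmI}[Theorem~\ref{T:main}, Corollary~\ref{C:defectless}]\label{I:1}
Let $(K,v)$ be a henselian valued field with $\car(K)=0$ and $\car(Kv)=2$. Then
$$e(K,v)\leq u(K)\leq \su(K)\leq 2e(K,v).$$
In particular, $u(F)\leq 4u(K)$ for every function field in one variable $F/K$. If $(K,v)$ is defectless, then $e(K,v)=[vK:2vK]\cdot[Kv:Kv^{(2)}]$, and
$$[vK:2vK]\cdot\su(Kv)\leq \su(K)\leq 2\,[vK:2vK]\cdot\su(Kv).$$
\end{thmI}

The factor $4$ cannot be lowered (Example~\ref{E:sharp}). For discrete $v$ one obtains the bound conjectured in \cite{PS14}. For many residue fields, \eqref{eq:BDM} holds without any loss (Example~\ref{E:exact}).

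The local part of the proof works in any transcendence degree $n$. It bounds the $u$-invariant of completions by $2^{n+1}u(K)$ (Corollary~\ref{C:local}). The passage from the completions to $F$ uses the local-global principle for forms of dimension at least $3$ from \cite{CTPS12}, \cite{Meh19} and \cite{BDGMZ}, which needs $n=1$. One could hope that for $n=2$ the principle still holds once the dimension of the form exceeds some bound. Our second result shows that no such bound exists.

\begin{thmI}[Theorem~\ref{T:fail}]\label{I:2}
There is a function field in two variables $F/\rr(\!(t)\!)$ with the following property. For every $N\geq 3$, some anisotropic $N$-dimensional quadratic form over $F$ is isotropic over the henselization of $F$ at every nontrivial valuation whose valuation ring contains $\rr[\![t]\!]$.
\end{thmI}

In other settings, counterexamples to local-global principles for isotropy were given by Auel and Suresh \cite{AS22} and by Cassady \cite{Cas}. The feature of Theorem~\ref{I:2} is that the dimension is unbounded over a single field.

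We do not solve the general problem. For arbitrary fields it remains open, and over dyadic henselian fields we prove nothing about $u(F)$ itself in more than one variable.

Section~\ref{S:e} introduces $e(K,v)$ in rank $1$ and compares it with $u(K)$. The norm attached there to an anisotropic form goes back to Springer \cite{Spr55} and is central to \cite{MMW91} and \cite{ET11}. The argument imitates the proof of \eqref{eq:char2}. Section~\ref{S:growth} controls $e$ under field extensions by a dimension count in the manner of Tsen. The two theorems are proven in Sections~\ref{S:one} and~\ref{S:two}. For valuations we follow the notation of \cite{BDM} and refer to \cite{EP05}.

\section{Independence over the squares}\label{S:e}

In this section and the next, $K$ is a field of characteristic $0$ with a dyadic valuation $v$ of rank $1$. We write $|\cdot|$ for a corresponding absolute value, so that $0<|2|<1$, and $K^v$ for the completion. Norms on vector spaces are assumed to be ultrametric. We will often use that
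\begin{equation}\label{eq:frob}
\Big|\Big(\sum_i x_i\Big)^2-\sum_i x_i^2\Big|\leq |2|\cdot\max_i|x_i|^2 .
\end{equation}

Let $W$ be a normed $K$-vector space and $0<\theta\leq1$. Nonzero vectors $w_1,\dots,w_m\in W$ are called \emph{$\theta$-orthogonal} if $\|\sum x_jw_j\|\geq\theta\max\|x_jw_j\|$ for all $x\in K^m$. We call them \emph{$\theta$-independent} if this inequality is only required for square coefficients, that is, if
$$\Big\|\sum_j x_j^2w_j\Big\|\geq\theta\max_j\|x_j^2w_j\|\qquad\text{for all }x\in K^m.$$
We define $e(K,v)$, or $e(K)$ for short, as the supremum of all $m\in\nat$ such that $K$ contains a $\theta$-independent family of length $m$ for every $\theta<1$. Clearly $e(K)\geq1$.

A $\theta$-independent family in $K$ remains so in $K^v$, by continuity. Moreover, $\theta$-independence is preserved when each member $a$ is changed by less than $\theta|a|$. Hence $e(K)=e(K^v)$.

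We recall a standard fact on normed spaces.

\begin{lem}\label{L:orth}
Assume that $K$ is complete. Let $V$ be a finite-dimensional normed $K$-vector space and $0<\theta<1$. Then $V$ has a $\theta$-orthogonal basis. Furthermore, every subspace $U$ has a complement $U'$ such that $\|x+y\|\geq\theta\max\{\|x\|,\|y\|\}$ for all $x\in U$ and $y\in U'$.
\end{lem}
\begin{proof}
Fix $\kappa<1$ with $\kappa^{\dim V}\geq\theta$. A proper subspace $U$ is closed, so there is $y\neq0$ whose distance to $U$ is at least $\kappa\|y\|$. Then $\|x+cy\|\geq\kappa\max\{\|x\|,\|cy\|\}$ for $x\in U$ and $c\in K$. Replace $U$ by $U+Ky$ and repeat. The vectors so chosen span a suitable complement. If we start from $U=0$, they form a $\theta$-orthogonal basis.
\end{proof}

A dyadic henselian field contains a root of $X^2+X+2$, and hence a square root of $-7$. In particular it is nonreal.

\begin{thm}\label{T:local}
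If $v$ is henselian, then $e(K)\leq u(K)\leq 2e(K)$.
\end{thm}
\begin{proof}
If $a_1,\dots,a_m\in K$ are $\theta$-independent, then $\la a_1,\dots,a_m\ra$ is anisotropic. This gives the first inequality.

Elements of $K$ close to $1$ are squares. Hence a nontrivial zero over $K^v$ of a regular diagonal form over $K$ can be moved to a zero over $K$. For the second inequality we may therefore assume that $K$ is complete.

Let $\varphi$ be an anisotropic form on a space $V$ of dimension $N$, and set $\mathfrak b(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. We claim that
$$|\mathfrak b(x,y)|^2\leq|\varphi(x)\varphi(y)|\qquad\text{for all }x,y\in V.$$
Otherwise $x$ and $y$ are linearly independent and $c=\varphi(x)\varphi(y)\mathfrak b(x,y)^{-2}$ satisfies $|c|<1$. By Hensel's Lemma, $T^2+T+c$ then has a root $\lambda\in K$. The vector $x+\lambda\mathfrak b(x,y)\varphi(y)^{-1}y$ is a nontrivial zero of $\varphi$, a contradiction. It follows that $\|x\|=|\varphi(x)|^{1/2}$ defines a norm on $V$.

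Fix $\theta<1$. For $0\leq m\leq\lceil N/2\rceil$ we construct $\theta^m$-orthogonal vectors $y_1,\dots,y_m$ with $\mathfrak b(y_i,y_j)=0$ for $i\neq j$. Suppose that these are given for some $m<N/2$. Let $U$ be their span, and let $U'$ be a complement as in Lemma~\ref{L:orth}. Both $U'$ and $U^\perp=\{y\in V\mid \mathfrak b(U,y)=0\}$ have codimension at most $m$. As $2m<N$, they share a nonzero vector, which we take as $y_{m+1}$.

Now let $m=\lceil N/2\rceil$ and $a_i=\varphi(y_i)$. For $x\in K^m$ we have
$$\Big|\sum_i a_ix_i^2\Big|=\Big\|\sum_i x_iy_i\Big\|^2\geq\theta^{2m}\max_i|a_ix_i^2|.$$
Since $\theta<1$ was arbitrary, we conclude that $e(K)\geq N/2$.
\end{proof}

\section{Behaviour under field extensions}\label{S:growth}

To bound $e$ from above, we use a notion dual to independence. For $0<\theta<1$, a family $a_1,\dots,a_m$ in $K$ is called \emph{$\theta$-spanning} if for every $c\in K$ there is $x\in K^m$ with
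$$\Big|c-\sum_i a_ix_i^2\Big|\leq\theta|c|\qquad\text{and}\qquad |2|\cdot\max_i|a_ix_i^2|\leq\theta|c|.$$

\begin{lem}\label{L:span}
If $e=e(K)$ is finite, then $K$ has a $\theta$-spanning family of length $e$ for some $\theta$ with $|2|\leq\theta<1$.
\end{lem}
\begin{proof}
Choose $\theta<1$ so close to $1$ that $\theta^2\geq|2|$ and $K$ has no $\theta^2$-independent family of length $e+1$. Let $a_1,\dots,a_e\in K$ be $\theta$-independent and let $c\in K^\times$. The family $a_1,\dots,a_e,-c$ is not $\theta^2$-independent. In a tuple witnessing this, the last entry is nonzero, so we may take it to be $1$. Thus there is $x\in K^e$ such that $s=\sum a_ix_i^2$ and $\mu=\max|a_ix_i^2|$ satisfy
$$|s-c|<\theta^2\max\{\mu,|c|\}.$$
If $\mu>|c|$, then $|s-c|<\theta\mu\leq|s|$, whereby $|c|=|s|\geq\theta\mu$. So in any case $\max\{\mu,|c|\}\leq\theta^{-1}|c|$. This yields $|s-c|\leq\theta|c|$ and $|2|\mu\leq\theta|c|$.
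\end{proof}

It is essential below that the condition on $\eta$ does not depend on $W$.

\begin{lem}\label{L:count}
Assume that $K$ is complete and has a $\theta$-spanning family $a_1,\dots,a_e$. Let $W$ be a finite-dimensional normed $K$-vector space and $\theta<\eta\leq 1$. Then any $\eta$-independent family in $W$ has length at most $e\cdot\dim W$.
\end{lem}
\begin{proof}
Fix $\kappa<1$ with $\theta/\kappa<\eta$ and a $\kappa$-orthogonal basis $(f_k)$ of $W$. Consider nonzero vectors $w_j=\sum_kc_{jk}f_k$ for $1\leq j\leq m$, where $m>e\cdot\dim W$. Choose $y_{ijk}\in K$ with
$$\Big|c_{jk}-\sum_ia_iy_{ijk}^2\Big|\leq\theta|c_{jk}|\qquad\text{and}\qquad|2|\cdot|a_iy_{ijk}^2|\leq\theta|c_{jk}|.$$
The linear equations $\sum_jx_jy_{ijk}=0$, one for each pair $(i,k)$, have a common solution $x\neq0$ in $K^m$. By \eqref{eq:frob}, we obtain for all $i$ and $k$ that
$$\Big|a_i\sum_jx_j^2y_{ijk}^2\Big|\leq|2|\max_j|a_ix_j^2y_{ijk}^2|\leq\theta\max_j|x_j^2c_{jk}|.$$
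Hence $|\sum_jx_j^2c_{jk}|\leq\theta\max_j|x_j^2c_{jk}|$ for every $k$. As $\|c_{jk}f_k\|\leq\kappa^{-1}\|w_j\|$, it follows that
$$\Big\|\sum_jx_j^2w_j\Big\|\leq\frac\theta\kappa\max_j\|x_j^2w_j\|.$$
So $w_1,\dots,w_m$ are not $\eta$-independent.
\end{proof}

\begin{thm}\label{T:growth}
Let $(L,w)/(K,v)$ be an extension of valued fields of rank $1$ such that $L/K$ has transcendence degree $n\in\nat$. Then $e(L)\leq2^ne(K)$.
\end{thm}
\begin{proof}
We may assume that $e=e(K)$ is finite. Replacing $K$ by $K^v$ and $L$ by the compositum $K^vL$ in $L^w$, we may further assume that $K$ is complete. Let $\theta$ be as in Lemma~\ref{L:span}, and fix $\kappa<1$ with $\kappa^3>\theta$. It suffices to show that $m\leq 2^ne$ for any $\kappa$-independent family $b_1,\dots,b_m$ of the field $L$.

For $d\in\nat$, let $V_d\subseteq L$ be the $K$-span of the monomials of degree at most $d$ in $b_1,\dots,b_m$, normed by $|\cdot|$. Let $(f_k)$ be a $\kappa$-orthogonal basis of $V_d$. We claim that the products $b_jf_k^2$ form a $\kappa^3$-independent family in the $K$-vector space $V_{2d+1}$.

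Let $x_{jk}\in K$ be given, not all zero. Set $\mu=\max|x_{jk}^2b_jf_k^2|$ and $g_j=\sum_kx_{jk}f_k$. Then
$$\Big|\sum_jb_jg_j^2\Big|\geq\kappa\max_j|b_jg_j^2|\geq\kappa^3\mu.$$
By \eqref{eq:frob}, the sums $\sum_jb_jg_j^2$ and $\sum_{j,k}x_{jk}^2b_jf_k^2$ differ by at most $|2|\mu<\kappa^3\mu$. This proves the claim.

Now Lemma~\ref{L:count} gives
$$m\cdot\dim V_d\leq e\cdot\dim V_{2d+1}\qquad\text{for all }d\in\nat.$$
For large $d$, the number $\dim V_d$ is a nonzero polynomial in $d$ of degree at most $n$, namely the affine Hilbert polynomial of $K[b_1,\dots,b_m]$. Letting $d$ tend to infinity, we obtain that $m\leq2^ne$.
\end{proof}

\begin{cor}\label{C:local}
In the situation of Theorem~\ref{T:growth}, we have $u(L^w)\leq2^{n+1}e(K)$. If $v$ is henselian, then $u(L^w)\leq 2^{n+1}u(K)$, and every algebraic extension $L/K$ satisfies $u(L)\leq2e(K)$.
\end{cor}
\begin{proof}
Combine Theorem~\ref{T:growth} with Theorem~\ref{T:local}.
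\end{proof}

A henselian valued field $(K,v)$ is \emph{defectless} if $[L:K]=[vL:vK]\cdot[Lv:Kv]$ for every finite extension $L/K$. In rank $1$ this means that $L$ has a $1$-orthogonal $K$-basis. Then the distance from an element of $L$ to any $K$-subspace of $L$ is attained; see \cite[Sect.~2.4.1]{BGR84}.

\begin{prop}\label{P:defectless}
We have $e(K)\geq[vK:2vK]\cdot[Kv:Kv^{(2)}]$, with equality if $(K,v)$ is henselian and defectless.
\end{prop}
\begin{proof}
Choose elements of $K^\times$ whose values represent $vK/2vK$, and units whose residues form a $Kv^{(2)}$-basis of $Kv$. Let $(a_i)$ be the family of products of one element of each kind. Any finite subfamily is $1$-independent, which gives the inequality.

Assume now that $(K,v)$ is henselian and defectless and that this family has finite length $m$. By its construction,
\begin{equation}\label{eq:lead}
\text{for each $c'\in K^\times$ there is $z\in K^m$ with }\Big|c'-\sum_i a_iz_i^2\Big|<|c'|.
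\end{equation}
Let $c\in K^\times$. In the finite extension $K(\sqrt c,\sqrt{a_1},\dots,\sqrt{a_m})$, choose $y=\sum x_i\sqrt{a_i}$ with $x\in K^m$ such that $\delta=\sqrt c-y$ has minimal absolute value. Then $|y|^2\leq|c|$. By \eqref{eq:frob} and $1$-independence, $|y|^2=\max|a_ix_i^2|$. For $c'=c-\sum a_ix_i^2$ we therefore obtain that $|\delta^2-c'|\leq|2c|$.

Suppose that $|c'|>|2c|$. Take $z$ as in \eqref{eq:lead} and set $y'=\sum z_i\sqrt{a_i}$. Then both $\delta^2$ and $y'^2$ differ from $c'$ by less than $|c'|$. As $|2|<1$, this gives $|\delta-y'|^2<|c'|=|\delta|^2$, contradicting the choice of $y$.

Hence $|c'|\leq|2c|$, so $a_1,\dots,a_m$ is a $|2|$-spanning family of $K$. By density, it is also one of $K^v$. Lemma~\ref{L:count}, applied to $W=K^v$, yields that $e(K)\leq m$.
\end{proof}

\section{Function fields in one variable over a dyadic henselian field}\label{S:one}

We use the following local-global principle, which allows any residue characteristic. It is \cite[Theorem~4.4]{BDGMZ}, based on \cite{Meh19}; see also \cite[Theorem~7.1]{BDD} and its application in \cite[Sect.~7]{BDM}.

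\begin{thm}\label{T:LGP}
Let $K$ be a field of characteristic $0$ with a henselian valuation $v$ of rank $1$, and let $F/K$ be a function field in one variable. An anisotropic quadratic form over $F$ of dimension at least $3$ stays anisotropic over $F^w$ for some rank-$1$ valuation $w$ on $F$ with $\mc O_v\subseteq\mc O_w$.
\end{thm}

Let now $(K,v)$ be a henselian valued field of arbitrary rank with $\car(K)=0$ and $\car(Kv)=2$. Let $\Delta$ be the smallest convex subgroup of $vK$ containing $v(2)$, and $\Delta'$ the largest one not containing $v(2)$. Then $v$ is composed of three henselian valuations:
\begin{itemize}
\item $v_0$ on $K$, with value group $vK/\Delta$ and residue field $K_1$ of characteristic~$0$;
\item $v_1$ on $K_1$, of rank $1$, with value group $\Delta/\Delta'$ and residue field $K_2$ of characteristic $2$;
\item $v_2$ on $K_2$, with value group $\Delta'$ and residue field $Kv$.
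\end{itemize}
We extend the definition from Section~\ref{S:e} by setting
$$e(K,v)=[v_0K:2v_0K]\cdot e(K_1,v_1).$$

\begin{thm}\label{T:main}
We have $e(K,v)\leq u(K)\leq\su(K)\leq2e(K,v)$. In particular, $u(F)\leq4u(K)$ for every function field in one variable $F/K$.
\end{thm}
\begin{proof}
The middle inequality holds for any field, by \cite[Prop.~5.9]{BDM}. Since $v_0$ is not dyadic, we have $u(K)=[v_0K:2v_0K]\cdot u(K_1)$ by \cite[Prop.~4.6]{BDM}, and $\su(K)=[v_0K:2v_0K]\cdot\su(K_1)$ by \eqref{eq:BDM}. We may therefore assume that $v$ has rank $1$. The first inequality then holds by Theorem~\ref{T:local}.

Let $F/K$ be a function field in one variable. By Theorem~\ref{T:LGP}, it suffices to show that $u(F^w)\leq4e(K)$ for every rank-$1$ valuation $w$ on $F$ with $\mc O_v\subseteq\mc O_w$.

If $w$ is nontrivial on $K$, then we may assume that $w$ extends $v$, and the bound is Corollary~\ref{C:local} with $n=1$. If $w$ is trivial on $K$, then $w$ is discrete and $Fw$ is a finite extension of $K$. In this case $u(F^w)=2u(Fw)$ by \cite[Prop.~4.6]{BDM}, and $u(Fw)\leq2e(K)$ by Corollary~\ref{C:local}.
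\end{proof}

\begin{cor}\label{C:defectless}
Assume that $(K,v)$ is defectless. Then $e(K,v)=[vK:2vK]\cdot[Kv:Kv^{(2)}]$ and
$$[vK:2vK]\cdot\su(Kv)\leq\su(K)\leq2\,[vK:2vK]\cdot\su(Kv).$$
If $\su(Kv)=2[Kv:Kv^{(2)}]$, then the first inequality is an equality.
\end{cor}
\begin{proof}
Finite extensions of $K_1$ or $K_2$ lift to extensions of $K$ of the same degree, so $v_1$ and $v_2$ are defectless. Proposition~\ref{P:defectless} gives
$$e(K_1,v_1)=[v_1K_1:2v_1K_1]\cdot[K_2:K_2^{(2)}].$$
As all finite subextensions of $K_2^{1/2}/K_2$ are defectless, we have
$$[K_2:K_2^{(2)}]=[\Delta':2\Delta']\cdot[Kv:Kv^{(2)}].$$
The index $[G:2G]$ is multiplicative in short exact sequences of torsion-free abelian groups. This yields the formula for $e(K,v)$.

The lower bound on $\su(K)$ is \cite[Prop.~5.7]{BDM}. The remaining claims follow from Theorem~\ref{T:main}, since $[Kv:Kv^{(2)}]\leq u(Kv)\leq\su(Kv)$.
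\end{proof}

Henselian discretely valued fields of characteristic $0$ are defectless. For them we obtain that $u(F)\leq8[Kv:Kv^{(2)}]$, as conjectured in \cite{PS14}.

\begin{ex}\label{E:exact}
Let $k$ be a perfect field of characteristic $2$ having a finite extension of even degree. Assume that $(K,v)$ is defectless and that $Kv/k$ is finitely generated of transcendence degree $d$. Then $[Kv:Kv^{(2)}]=2^d$. By \cite[Cor.~4.5 and Prop.~5.4]{BDM}, every function field in one variable over $Kv$ has $u$-invariant at least $2^{d+2}$. Using \cite[Prop.~5.8]{BDM} for the lower bound, we find that
$$u(F)=2^{d+2}\,[vK:2vK]$$
for every function field in one variable $F/K$, whatever the value group.
\end{ex}

\begin{ex}\label{E:sharp}
Let $K$ be the quadratic closure of $\qq_2$, so that $u(K)=1$. The field $\qq_2$ has a Galois extension with group $A_4$. As $A_4$ has no nontrivial quotient of $2$-power order, this gives an extension of $K$ of degree $12$. By \cite[Prop.~5.4]{BDM} and Theorem~\ref{T:main}, we have $u(F)=4=4u(K)$ for every function field in one variable $F/K$. In view of \eqref{eq:BDM}, the bound is also attained over $K(\!(t_1)\!)\dots(\!(t_r)\!)$, whose $u$-invariant is $2^r$.
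\end{ex}

\section{Function fields in two variables}\label{S:two}

We now show that Theorem~\ref{T:LGP} does not extend to surfaces, no matter by which number one replaces the dimension bound $3$. The example has two familiar ingredients. One is a nonsquare on a curve which is everywhere locally a square, as in the appendix of \cite{CTPS12}. The other is a class in the first cohomology of a real surface which does not come from a divisor; see \cite[Chap.~11]{BCR98}. We will express the latter directly in terms of signs.

Let $K=\rr(\!(t)\!)$. Consider the smooth curves of genus $1$ in $\mathbb P^3_K$ given by
\begin{align*}
\wt C_1&:\quad r^2=x^2+z^2,\quad s^2=x^2+t^2z^2,\\
\wt C_2&:\quad r^2=y^2-z^2,\quad s^2=y^2-4z^2.
\end{align*}
On either curve, the involution $\tau:(r,s)\mapsto(-r,-s)$ has no geometric fixed point. Let $C_1$ and $C_2$ be the quotients. Setting $z=1$, we have
\begin{align*}
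K(C_1)&=K(x)\big(\sqrt{(x^2+1)(x^2+t^2)}\big),\\
K(C_2)&=K(y)\big(\sqrt{(y^2-1)(y^2-4)}\big).
\end{align*}
Let $a=x^2+1$ and $b=y^2-1$. The two \'etale double covers are obtained by adjoining $\sqrt a$ and $\sqrt b$. Hence the divisors of $a$ on $C_1$ and of $b$ on $C_2$ have even coefficients. Let $S=C_1\times C_2$ and $F=K(S)$.

\begin{thm}\label{T:fail}
For every $m\geq1$, the quadratic form
$$\varphi=\la b,-ab\ra\perp m\times\la1\ra$$
is anisotropic over $F$. It is isotropic over the henselization of $F$ at every nontrivial valuation $w$ with $\rr[\![t]\!]\subseteq\mc O_w$.
\end{thm}
\begin{proof}
We begin with the local statement. Suppose first that $w$ is nontrivial on $K$, so that $w(t)>0$. If $w(x)>0$, then $a=1+x^2$ is a square in the henselization. If $w(x)\leq0$, then $x^2+t^2=x^2(1+t^2x^{-2})$ is a square there, and hence again so is $a$. Thus $\varphi$ becomes isotropic.

Suppose now that $w$ is trivial on $K$. Up to square factors, $a$ and $b$ are units at the centre of $w$ on $S$. Let $\alpha,\beta\in Fw$ be the residues of these units. By Hensel's Lemma, it suffices to show that $\psi=\la\beta,-\alpha\beta\ra\perp m\times\la1\ra$ is isotropic over $Fw$.

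Let $\omega$ be any valuation on $Fw$ extending the $t$-adic valuation of $K$. Applying the first case to the composition of $w$ and $\omega$, we see that $\alpha$ is a square in the henselization of $(Fw,\omega)$. If $Fw/K$ is algebraic, then $(Fw,\omega)$ is henselian and we are done. Otherwise $Fw/K$ is a function field in one variable, by \cite[Theorem~3.4.3]{EP05}. A nontrivial valuation on $Fw$ which is trivial on $K$ has a residue field which is finite over $K$ and hence henselian. It therefore has the same henselization as one of the valuations $\omega$. So $\psi$ is isotropic over all completions occurring in Theorem~\ref{T:LGP}. Since $\dim(\psi)\geq3$, it is isotropic over $Fw$.

It remains to prove anisotropy. We extend scalars to a real closure $R$ of $K$. Let $Y=\wt C_1\times C_2$ and let $\pi:Y\to S$ be the \'etale double cover, with involution $\tau$. Suppose that $\varphi$ is isotropic over the real field $R(S)$. As $m\times\la1\ra$ is anisotropic, there is $g\in R(Y)^\times$ such that
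\begin{equation}\label{eq:sos}
-b\cdot g\cdot\tau(g)\ \text{ is a sum of squares in }R(S).
\end{equation}

Call a prime divisor $D$ on $Y$ \emph{real} if its function field is real. A nonzero sum of squares has even order along such a divisor. By \eqref{eq:sos} we get that $\ord_D(g)\equiv\ord_{\tau D}(g)\bmod 2$ for every real $D$. The sum of the real prime divisors along which $g$ has odd order is thus invariant under $\tau$. Hence it equals $\pi^*E$ for a divisor $E$ on $S$.

The cross-ratio of the branch points $\pm \sqrt{-1},\pm t\sqrt{-1}$ of $C_1\to\mathbb P^1$ is transcendental over $\qq$, and so is the $j$-invariant of $C_1$. As $C_2$ is defined over $\qq$, the Jacobians of $C_1$ and $C_2$ are not geometrically isogenous. Both curves have $R$-points, so it follows that $\mathsf{Pic}(S)=\mathsf{Pic}(C_1)\times\mathsf{Pic}(C_2)$. Hence there are $h\in R(S)^\times$ and divisors $A$ on $\wt C_1$ and $B$ on $C_2$ with
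$$\pi^*(E-\mathsf{div}(h))=A\times C_2+\wt C_1\times B.$$
Replacing $g$ by $g/h$ preserves \eqref{eq:sos}. After this change, the order of $g$ along any real prime divisor has the parity of the coefficient of that divisor in $A\times C_2+\wt C_1\times B$.

Let $\Sigma$ be the reduced union of the supports of $\mathsf{div}(g)$, $A\times C_2$ and $\wt C_1\times B$. For all but finitely many $Q\in C_2(R)$, the curve $\wt C_1\times\{Q\}$ meets $\Sigma$ transversally and only in smooth points of $\Sigma$. A smooth $R$-point of $\Sigma$ lies on a unique component, and this component is real. For such $Q$, the order of $g(\cdot,Q)$ at any $P\in\wt C_1(R)$ therefore has the parity of the coefficient of $P$ in $A$. This parity does not depend on $Q$.

The function $b$ is negative at the $R$-points of $C_2$ with $-1<y<1$ and positive at those with $y>2$. Both sets are infinite. So we may choose $Q_-$ and $Q_+$ as above with $b(Q_-)<0<b(Q_+)$. The function
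$$f=g(\cdot,Q_-)\cdot g(\cdot,Q_+)\in R(\wt C_1)^\times$$
has even order at all $R$-points. Hence, away from its zeros and poles, it has constant sign on each semialgebraically connected component of $\wt C_1(R)$. On the other hand, \eqref{eq:sos} gives $f(P)f(\tau P)<0$ for all but finitely many $P\in\wt C_1(R)$.

But $P$ and $\tau P$ lie in the same component. Indeed, write $P=(x:z:1:s)$. Move $(x,z)$ along half of the circle $x^2+z^2=1$ and let $s=\pm\sqrt{x^2+t^2z^2}$ vary continuously. This path ends in $(-x:-z:1:s)=\tau P$. We have reached a contradiction, so $\varphi$ is anisotropic.
\end{proof}

Thus a dimension bound alone cannot, in general, carry local isotropy over to function fields in several variables. Corollary~\ref{C:local} nevertheless suggests the following.

\begin{qu}
Let $K$ be a dyadic henselian field and $F/K$ an extension of transcendence degree $n$. Is $u(F)\leq2^{n+1}u(K)$?
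\end{qu}

\end{document}
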